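\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[A conical singularity for capillary water waves]{Formation and resolution of a conical singularity\\ for the 3-D capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3-D water wave system with surface tension for a fluid that is at rest at time zero and fills a circular cone. We show that every cone close to a half-space has a self-similar evolution that is smooth for $t\neq0$. In particular, a smooth surface with bounded curvature, bounding a flow of finite kinetic energy, can develop a conical point where the curvature and the velocity blow up. We also determine the ripples at infinity that carry the singularity for $t\neq 0$. Finally, we relate the result to the recoil of drops.
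\end{abstract}
\maketitle

\section{Introduction}

\subsection{Scale invariant data for capillary water waves}
We consider an incompressible, inviscid and irrotational fluid that occupies a domain $\Omega(t)\subset\R^3$ and is driven by surface tension:
\begin{equation}\label{WW}
\left\{\begin{array}{ll}\Delta\Phi=0&\text{in }\Omega(t),\\[2pt]
V_n=\partial_n\Phi,\quad \Phi_t+\frac12|\nabla\Phi|^2+\frac49\kappa=0&\text{on }\partial\Omega(t).\end{array}\right.
\end{equation}
Here $n$ is the outer normal, $V_n$ is the normal velocity of the surface and $\kappa=\operatorname{div}n$. The value $\frac49$ of the surface tension is a choice of units.

The system is locally well-posed for regular surfaces \cite{CS,ABZ}, and small localized solutions are global \cite{GMS}. In the planar case a surface can touch itself in finite time while remaining regular \cite{CCFGG}. The scaling $(t,X)\mapsto(\lambda^{3/2}t,\lambda X)$ makes $\dot H^2(\R^2)$ critical for the elevation. All these results are well above that level. They exclude the invariant datum
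\begin{equation}\label{cone}
\Omega(0)=\mathcal C_\beta=\{(x,x_3)\in\R^2\times\R:\ x_3<|x|\tan\beta\},\qquad \nabla\Phi(0)=0 .
\end{equation}
For this datum one expects a solution of the form
\begin{equation}\label{ss}
\Omega(t)=|t|^{2/3}\Omega,\qquad \Phi(t,X)=\tfrac23\operatorname{sgn}(t)|t|^{1/3}\varphi\big(X/|t|^{2/3}\big).
\end{equation}
In the variable $z=X/|t|^{2/3}$ the system becomes
\begin{equation}\label{prof}
\Delta\varphi=0\ \text{ in }\Omega,\qquad \partial_n\varphi=z\cdot n,\quad \tfrac12\varphi-z\cdot\nabla\varphi+\tfrac12|\nabla\varphi|^2+\kappa=0\ \text{ on }\partial\Omega .
\end{equation}

This ansatz is due to Keller and Miksis \cite{KM}, who computed the profiles for planar wedges; see \cite{L} for the linearized problem. The conical profiles were studied numerically and by formal asymptotics by Sierou and Lister \cite{SL}. Existence proofs are recent. For the Hele-Shaw flow with surface tension, which is parabolic, wedges were treated in \cite{AP} and cones in \cite{WY}. Corners of generalized SQG fronts were treated in \cite{GP}. The closest work is the construction of self-similar capillary water waves in \cite{CCGGP}. As far as we know, the existence theory for \eqref{WW} has been limited to planar corners, and the conical problem \eqref{cone} has remained open.

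\subsection{The singularity seen at high frequencies}
Our starting point is an observation of Banica and Vega \cite{BV} on the Schr\"odinger map $T_t=T\wedge T_{xx}$. They consider solutions close to the self-similar ones of \cite{GRV}, for which $T(0)$ has a jump. For $t\neq0$ the jump has disappeared, and yet $|\widehat{T_x}(t,\xi)|$ has a nonzero limit as $|\xi|\to\infty$. They compute this limit by stationary phase from the oscillations of $T(t)$ at spatial infinity, after correcting them by a logarithmic phase.

The same mechanism is present here. The solution of the linearized problem with elevation $\beta|x|$ at $t=0$ has at $t=1$ the Fourier transform
$$-2\pi\beta|\xi|^{-3}\cos\Lambda(\xi),\qquad \Lambda(\xi)=\tfrac23|\xi|^{3/2}.$$
The tip is thus stored in ripples of frequency $r^2$ and slope $r^{-3}$ at distance $r$. In \cite{BV} the high frequency limit is a property of solutions that are already known. We shall use it as an unknown $A\in\mathbb C$, from which the solution is built.

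The nonlinear problem is borderline. Inverting the linearized operator on these ripples loses a factor $r^3$. The quadratic terms gain exactly $r^{-3}$, and so do the terms due to the curvature of the cone. We therefore prescribe the ripples together with a logarithmic phase and a second harmonic, and we solve for a remainder that decays faster. As conformal maps are not available, the remainder is represented by layer potentials.

Choosing the amplitude of a ripple so that the remainder decays is an idea of Beale \cite{B}. A tail with a logarithmic phase and a higher harmonic was used for mKdV profiles in \cite{CCV}. Our second harmonic is the one of Crapper's waves \cite{Cr}.

\subsection{Existence of the conical profiles}
In a meridian half-plane, let $r$ be the coordinate along the generator of $\mathcal C_\beta$ and let $y$ be the coordinate along its outer normal. We write $\jb z=(1+|z|^2)^{1/2}$.

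\begin{theorem}\label{th}
There exist $\beta_0,C>0$ such that for $0<|\beta|\leq\beta_0$ the system \eqref{prof} has an axisymmetric solution with the following properties.

i) The surface $\partial\Omega$ is a smooth graph of slope at most $C|\beta|$, and $\varphi\in C^\infty(\overline\Omega)$. The velocity and the second fundamental form satisfy
\begin{equation}\label{decay}
|\nabla\varphi(z)|\leq C|\beta|\jb z^{-13/8},\qquad |\mathrm{II}(z)|\leq C|\beta|\jb z^{-5/8}.
\end{equation}

ii) For $r\geq3$ the surface is given by $y=\eta(r)$, where $|\eta|\leq C|\beta|r^{-23/8}$ and
\begin{equation}\label{asym}
\Big|\eta'(r)-r^{-3}\,\Im\Big(A\,e^{-i\left(\frac{r^3}3+\frac56\tan\beta\,\log r\right)}\Big)\Big|\leq C|\beta|r^{-15/4}.
\end{equation}
The constant $A$ satisfies $A=-i\sqrt2\,\beta+o(\beta)$ as $\beta\to0$.

iii) The solution \eqref{ss} of \eqref{WW} is smooth for $t\neq0$ and attains \eqref{cone} as $t\to0^\pm$. More precisely, the surface is within $C|t|^{2/3}$ of $\partial\mathcal C_\beta$, and for some $c_1,c_2,c_3\in(0,\infty)$
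$$\|\nabla\Phi(t)\|_{L^2}^2=c_1|t|^{4/3},\qquad \|\nabla\Phi(t)\|_{L^\infty}=c_2|t|^{-1/3},\qquad \|\mathrm{II}(t)\|_{L^\infty}=c_3|t|^{-2/3}.$$
\end{theorem}

\subsection{Link with the recoil of drops}
An inviscid drop is observed to be conical at the time of pinch-off \cite{DHL}, which is the motivation of \cite{SL}. The scaling \eqref{ss} was also reported for the collapse of surface cavities \cite{Z}. Theorem \ref{th} concerns only flat cones at rest, and in this regime it gives:
\begin{itemize}
\item for $t>0$, the recoil of a tip ($\beta<0$) or the filling of a dimple ($\beta>0$);
\item for $t<0$, the formation of a point singularity without any self-intersection;
\item a continuation through the singular time.
\end{itemize}
The singularity comes from the focusing of short waves arriving from infinity, as in the dispersive blow-up of \cite{BS}. Indeed, \eqref{asym} implies that $\eta$ is not in $H^2(\R^2)$ near infinity. Thus the smooth data at $t=-1$ lie outside the Sobolev classes of the local theory.

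\section{Proof of Theorem \ref{th}}

We set $\delta=\frac34$, $\gamma=\frac78$, $r=|x|$ and $S=x\cdot\nabla$ on $\R^2$. We fix a smooth function $\chi(r)$ equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$. Let $\mathcal A_1=\{r<2\}$, and let $\mathcal A_R=\{R/2<r<2R\}$ for dyadic $R\geq2$. We use the norms
$$\|g\|_{W^{k,p}_m}=\sup_R R^m\|g(R\,\cdot)\|_{W^{k,p}(R^{-1}\mathcal A_R)},\qquad L^p_m=W^{0,p}_m,$$
so that $m$ is a rate of decay. The source terms will be in $\cF=\cF_1\times\cF_2$ and the remainders in $\cX=\cX_1\times\cX_2$, where
\begin{align*}
\cF_1&=W^{1,8}_{2+\gamma}+L^8_{5+\delta},\qquad\qquad \cF_2=W^{1,8}_{1+\gamma}+L^4_{4+\delta},\\
\cX_1&=\{h\in L^\infty_{2+\gamma}:\ \nabla h\in L^\infty_{3+\delta},\ \nabla^2h\in L^4_{1+\delta}\},\\
\cX_2&=W^{2,8}_{1+\gamma}+\{\mu\in L^\infty_{4+\delta}:\ \nabla\mu\in L^8_{2+\delta}\}.
\end{align*}
All scalar unknowns and sources are radial. By a partition of unity, a norm in a sum space can be estimated separately on each $\mathcal A_R$. Constants do not depend on the small parameters $\beta$ and $A$, and we put $\epsilon=|\beta|+|A|$.

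\begin{proof}
The proof relies on Lemmas \ref{tail}, \ref{lin} and \ref{layer}, which are stated and proved afterwards.

\emph{Step 1: the equations.} Let $\ell$ be a smooth radial function equal to $r$ for $r\geq1$. For $\eta$ radial and small in $W^{1,\infty}$ define
$$\Gamma=(x\cos\beta,\ \ell\sin\beta),\quad \nu=(-\sin\beta\,\nabla\ell,\ \cos\beta),\quad Z=\Gamma+\eta\nu,\quad N=\partial_1Z\wedge\partial_2Z .$$
Then $Z$ parametrizes a Lipschitz graph, and we call $\Omega_\eta$ the domain below it. Let $w(x)$ and $v(x)$ be the values at $Z(x)$ of a harmonic function $\varphi$ and of its gradient. The boundary conditions in \eqref{prof} read $\mathcal R=(\mathcal K,\mathcal B)=0$, with
$$\mathcal K=\frac{N\cdot(Z-v)}{N\cdot\nu},\qquad \mathcal B=\tfrac12w-Z\cdot v+\tfrac12v\cdot v+\kappa[\eta].$$
For $r\geq1$ the vectors $e=\partial_r\Gamma$ and $\nu$ are orthonormal, $\Gamma=re$, and
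\begin{equation}\label{Kk}
\begin{gathered}
\mathcal K=\eta-r\eta'-\nu\cdot v+\eta'\,e\cdot v,\\
\kappa[\eta]=-\frac{\eta''}{(1+\eta'^2)^{3/2}}-\frac{\tan\beta+\eta'}{(r-\eta\tan\beta)(1+\eta'^2)^{1/2}}.
\end{gathered}
\end{equation}
The linearization of $\mathcal R$ at the plane at rest is
$$\cL(h,\psi)=\big((1-S)h-|D|\psi,\ (\tfrac12-S)\psi-\Delta h\big).$$

\emph{Step 2: the ansatz.} Set
\begin{equation}\label{par}
m=\tfrac23\tan\beta,\quad \lambda=\tfrac56\tan\beta,\quad c_*=-\tfrac16\tan\beta+\tfrac52i,\quad E(\zeta)=\zeta^{-i\lambda}e^{-i\zeta^3/3},
\end{equation}
and for $A\in\mathbb C$ define
\begin{gather}
h_A=\chi\,\Re\big(Ar^{-5}(1+c_*r^{-3})E(r)-\tfrac14A^2r^{-8}E(r)^2\big),\label{hA}\\
\mathsf T_A=\chi\,\Re\big(Ar^{-5}e^{-ir^3/3}\,(1,ir)\big).\notag
\end{gather}
Note that $|\nabla^jh_A|\leq C_j|A|\jb r^{2j-5}$. Lemma \ref{tail} gives a harmonic function $\varphi_A$ on $\Omega_{h_A}$, with boundary values $(w_A,v_A)$, such that $(h_A,\varphi_A)$ is an approximate solution.

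For densities $\mu$ and $\sigma$ let
\begin{equation}\label{G}
\mathcal G[\eta;\mu,\sigma](z)=\frac1{2\pi}\int_{\R^2}\left(\frac{(Z(x')-z)\cdot N(x')}{|Z(x')-z|^3}\,\mu(x')+\frac{\sigma(x')}{|Z(x')-z|}\right)dx'.
\end{equation}
We denote by $T[\eta;\mu,\sigma]=(w,v)$ the nontangential boundary values, from $\Omega_\eta$, of this function and of its gradient. By Green's formula and the decay of $\varphi_A$,
$$\varphi_A=\mathcal G[h_A;\mu_A,\sigma_A],\qquad \mu_A=\tfrac12w_A,\quad \sigma_A=\tfrac12N\cdot v_A,$$
where $N$ is the normal vector associated with $h_A$. We look for a solution of the form
\begin{equation}\label{ansatz}
\eta=h_A+h,\qquad \varphi=\mathcal G[\eta;\mu_A+\mu,\sigma_A],\qquad u=(h,\mu)\in\cX,
\end{equation}
and we write $\mathcal R(A,u)$ for its residual.

\emph{Step 3: the nonlinear terms.} Let $\mathcal Q(A,u)=\mathcal R(A,u)-\mathcal R(A,0)-\cL u$. We claim that $\mathcal Q$ is analytic in $u$ on a small ball of the complexification of $\cX$, that it is continuous in $A$, and that
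\begin{equation}\label{Q}
\|\mathcal Q(A,u)\|_{\cF}\leq C(\epsilon+\|u\|)\|u\| .
\end{equation}
The increments $(\dot w,\dot v)=(w,v)-(w_A,v_A)$ equal
$$\big(T[\eta;\mu_A,\sigma_A]-T[h_A;\mu_A,\sigma_A]\big)+\big(T[\eta;\mu,0]-T[0;\mu,0]\big)+T[0;\mu,0].$$
We apply Lemma \ref{layer} i) with $(a,b)=(\delta,0)$ to the first difference and with $(a,b)=(0,\delta)$ to the second one. We apply Lemma \ref{layer} ii) to the last term. Multiplication by $\nu$ preserves $\cF_1$, multiplication by $\Gamma$ maps $\cF_1$ into $\cF_2$, and $\cF_1\subset L^8_{2+\delta}$. Hence $\|\dot v\|_{L^8_{2+\delta}}\leq C\|u\|$ and
$$\|\nu\cdot\dot v-|D|\mu\|_{\cF_1}+\|\dot w-\mu\|_{\cF_2}+\|\Gamma\cdot\dot v-S\mu\|_{\cF_2}\leq C(\epsilon+\|u\|)\|u\| .$$

For $r\geq1$, by \eqref{Kk}, the other terms in the first component of $\mathcal Q$ are
$$h'\,e\cdot v_A+\eta'\,e\cdot\dot v .$$
They obey \eqref{Q} in $L^8_{5+\delta}$, since $v_A\in L^\infty_2$ and $\eta'\in L^\infty_3$. The other terms in the second component are
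$$-h\,\nu\cdot v_A-\eta\,\nu\cdot\dot v+v_A\cdot\dot v+\tfrac12\dot v\cdot\dot v+\big(\kappa[\eta]-\kappa[h_A]+\Delta h\big).$$
The first four obey \eqref{Q} in $L^4_{4+\delta}$ by H\"older's inequality. So does the bracket, which is bounded by
$$C(\epsilon+\|u\|)\Big(r^{-6}|h''|+\big(r^{-3}(|h''|+|h_A''|)+r^{-4}\big)|h'|+r^{-2}|h|\Big).$$

For $r\leq2$, the functions $\mathcal K$ and $\kappa$ are smooth in $(\beta,x)$ and analytic in $(\eta,\nabla\eta)$. They are affine in $v$ and in $\nabla^2\eta$ respectively. The corresponding errors in $L^8\times L^4$ therefore follow from Taylor's formula, and \eqref{Q} is proved.

All these expressions are bounded analytic functions of $(h_A,\mu_A,\sigma_A,v_A,u)$, viewed as independent variables in the norms just used. With Lemma \ref{tail} i), this gives the continuity in $A$.

\emph{Step 4: the fixed point.} By Lemma \ref{tail} ii),
$$\mathcal R(A,u)=\cL(\mathsf T_A+\mathsf T'_A+u)+\beta\,\cL\big(\ell,\tfrac23\jb r^{-1}\big)+\mathcal E(A)+\mathcal Q(A,u).$$
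By Lemma \ref{lin} there is a bounded real-linear map $\mathcal I:\cF\to\mathbb C\times\cX$ such that $(A,u)=\mathcal Ig$ solves $\cL(\mathsf T_A+\mathsf T'_A+u)=g$. Put $(A_*,u_*)=-\mathcal I\cL(\ell,\frac23\jb r^{-1})$. It suffices to solve
\begin{equation}\label{fix}
(A,u)=\beta(A_*,u_*)-\mathcal I\big(\mathcal E(A)+\mathcal Q(A,u)\big).
\end{equation}
Let $M_*=1+|A_*|+\|u_*\|$ and consider the set where $|A|\leq M_*|\beta|$ and $\|u\|\leq M_*|\beta|$. On it the last term of \eqref{fix} is $o(\beta)$. By \eqref{Q} and Cauchy's estimates, its Lipschitz constant in $u$ is $O(\beta)$. For small $\beta$ the second component of \eqref{fix} thus has a unique solution $u(A)$ in this set, which is real and continuous in $A$. Brouwer's theorem then solves the first component. We obtain $\mathcal R(A,u)=0$ almost everywhere, with
\begin{equation}\label{first}
(A,u)=\beta(A_*,u_*)+o(\beta).
\end{equation}
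The bounds on $\eta$ and $\eta'$ in ii) follow from \eqref{hA} and $\|h\|_{\cX_1}\leq C|\beta|$.

\emph{Step 5: regularity and decay.} The surface is a $W^{2,4}_{loc}$ graph, hence it is $C^{1,1/2}$. The nontangential maximal function of $\nabla\varphi$ is in $L^8_{loc}$, by the facts recalled in the proof of Lemma \ref{layer}. So $\varphi$ is a weak solution of the Neumann problem with datum $z\cdot n\in C^{1/2}$. Schauder theory gives $\varphi\in C^{1,1/2}$ up to the boundary. The equation $\mathcal B=0$ then gives $\kappa\in C^{1/2}$, so the surface is $C^{2,1/2}$. Iterating, we get smoothness, with bounds $O(\beta)$ on compact sets.

Let now $z\in\Omega$, with $|z|\sim R$ large and at distance $d$ from the surface. If $d\gtrsim R$, then \eqref{G} directly gives $|\nabla\varphi(z)|\leq C|\beta|R^{-2}\log R$. Otherwise we split the densities as in the proof of Lemma \ref{layer}. The far part satisfies the same bound. The maximal function of the gradient of the near part has $L^8$ norm at most $C|\beta|R^{-2}R^{1/4}$. By axial symmetry it dominates the size of that gradient at $z$ on a ring of area $\gtrsim Rd$. Therefore
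$$|\nabla\varphi(z)|\leq C|\beta|R^{-2}\big((R/d)^{1/8}+\log R\big).$$
This is the first bound in \eqref{decay} when $d\geq R^{-2}$.

It also bounds the quadratic mean of $\nabla\varphi$ by $C|\beta|R^{-13/8}$ on boundary balls of radius comparable to $R^{-2}$. Since $h''\in L^4_{7/4}$, we have $|h'(r_1)-h'(r_2)|\leq C|\beta|R^{-3/2}|r_1-r_2|^{3/4}$ on $\mathcal A_R$. After rescaling such a ball to unit size, the $C^{1/2}$ norms of $\eta'$ and $z\cdot n$ are thus $O(\beta R^{-3})$ and $O(\beta R^{-2})$. The local Schauder estimate gives the bound for $d\leq R^{-2}$ as well.

By \eqref{G}, $\varphi$ tends to zero along the axis, so $|\varphi|\leq C|\beta|\jb z^{-5/8}$. The equation $\mathcal B=0$ gives the same bound for $\kappa$. The last term of $\kappa$ in \eqref{Kk} is one of the principal curvatures and is $O(\beta/r)$. This completes the proof of i).

Statement iii) follows by scaling, as $\frac{13}8>\frac32$. The constants $c_j$ are positive because $\partial\Omega$ is not a plane, whereas $\nabla\varphi\equiv0$ would force it to be a smooth cone.

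\emph{Step 6: the amplitude.} The pair
$$(\mathsf h,\mathsf p)=(\ell,\tfrac23\jb r^{-1})+\mathsf T_{A_*}+\mathsf T'_{A_*}+u_*$$
solves $\cL(\mathsf h,\mathsf p)=0$. By \eqref{U} below, $\widehat{\mathsf h}=|\xi|^{-3}\Re(U_0e^{-i\Lambda})$ for $\xi\neq0$, with some constant $U_0$. Now $\mathsf h-|x|\in L^2$, and the Fourier transform of $|x|$ is $-2\pi|\xi|^{-3}$ for $\xi\ne0$. Letting $\xi\to0$, we get $U_0=-2\pi$.

We now let $|\xi|\to\infty$, as in \cite{BV}. The transform of $\ell$ decays rapidly there, and $\cX_1\subset H^2$. By the stationary phase formula \eqref{stat}, the function
$$|\xi|^{-1}\big(2\pi\cos\Lambda+\sqrt2\,\pi\,\Im(A_*e^{i\Lambda})\big)$$
is therefore square integrable on $\{|\xi|\geq1\}$. This forces $A_*=-i\sqrt2$, and \eqref{first} completes the proof.
\end{proof}

\begin{lemma}\label{tail}
For small $\epsilon$ there is an axisymmetric function $\varphi_A$, harmonic in a neighborhood of $\overline{\Omega_{h_A}}$, with the following properties.

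i) We have $\jb z|\varphi_A|+\jb z^2|\nabla\varphi_A|\leq C\epsilon$, and $(w_A,v_A)\in L^\infty_1\times L^\infty_2$ depends continuously on $A$.

ii) The residual of $(h_A,\varphi_A)$ is
$$\beta\,\cL\big(\ell,\tfrac23\jb r^{-1}\big)+\cL(\mathsf T_A+\mathsf T'_A)+\mathcal E(A),$$
and the three terms are in $\cF$. The map $A\mapsto\mathsf T'_A\in\cX$ is real-linear and independent of $\beta$. The map $\mathcal E$ is continuous, and $\|\mathcal E(A)\|_\cF=o(\epsilon)$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal O=\Omega_{c\jb r^{-2}}$ with $c$ small and fixed, and let $z_*=(0,0,1)$. In the meridian coordinates put $\zeta=r+iy$ and $\varrho=r-y\tan\beta$, so that $\varrho\cos\beta$ is the distance to the axis. Define
\begin{equation}\label{phin}
\phi_1=i\varrho^{-1/2}\zeta^{-7/2}E(\zeta),\qquad \phi_2=-\tfrac34i\varrho^{-1/2}\zeta^{-13/2}E(\zeta)^2 .
\end{equation}
Since $\varrho^{1/2}\phi_j$ is holomorphic in $\zeta$, we have $\Delta\phi_j=(2\varrho\cos\beta)^{-2}\phi_j$ in $\R^3$. Let $\chi_0(y)$ be smooth, equal to $1$ for $y\geq-\frac12$ and to $0$ for $y\leq-1$. Put $\tilde\phi_j=\chi(r)\chi_0(y)\phi_j$ and $g_j=\mathbf 1_{\mathcal O}\Delta\tilde\phi_j$.

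On the support of $g_j$ we have $|y|\leq1$ and $|E|\leq Ce^{r^2y}\leq C$. Hence $|g_j|\leq C\jb z^{-6}$. We set
\begin{gather*}
\Psi_j(z)=\frac1{4\pi}\int g_j(z')\Big(\frac1{|z-z'|}-\frac1{|z-z_*|}\Big)dz',\\
\varphi_A=\frac m{|z-z_*|}+\Re\sum_{j=1,2}A^j(\tilde\phi_j+\Psi_j).
\end{gather*}
This function is harmonic in $\mathcal O$.

For $|z|\sim R$ large we split $\Psi_j=\Psi^{near}+\Psi^{far}$, where $\Psi^{near}$ is the Newtonian potential of the part of $g_j$ with $|z'|\sim R$. As $g_j$ is supported in a layer of bounded thickness and $\int\jb z|g_j|<\infty$,
\begin{equation}\label{Psi}
|\Psi^{near}|\leq CR^{-5},\qquad |\nabla\Psi^{near}|\leq CR^{-6}\log R,\qquad |\nabla^k\Psi^{far}|\leq C_kR^{-2-k}.
\end{equation}
This gives the bounds in i). Interior estimates give $|\nabla^2\varphi_A|\leq C\epsilon$ for the points $\Gamma+s\nu$ with $|s|\leq\frac c2\jb r^{-2}$. The continuity in $A$ follows, since $|h_A-h_{A'}|\leq C|A-A'|\jb r^{-5}$.

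We show in \eqref{resid} that for large $r$ the residual of $h_A$ with the potential $m/|z|+\Re(A\phi_1+A^2\phi_2)$ is
$$\big(O(\epsilon r^{-8}),\ \tfrac12m^2r^{-4}+O(\epsilon r^{-7})\big).$$
The rest of $\varphi_A$ satisfies \eqref{Psi} with an extra factor $\epsilon$. Evaluating its far part at $\Gamma$, and bounding the error by Taylor's formula, we find that the full residual is $O(\epsilon)$ in
$$\big(W^{1,8}_3+L^\infty_{5+\gamma}\big)\times\big(W^{1,8}_2+L^\infty_{4+\gamma}\big).$$
So its part in $\{r\geq R_0\}$ is $O(\epsilon R_0^{-1/8})$ in $\cF$.

On compact sets, the harmonic functions $\tilde\phi_j+\Psi_j$ depend continuously on $\beta$ by dominated convergence. There the residual is therefore continuous in $A$, and it equals its linearization in $(\beta,A)$ up to $o(\epsilon)$. This linearization is $\beta\cL(\ell,\frac23\jb r^{-1})+\cL(\mathsf T_A+\mathsf T'_A)$, with
$$\mathsf T'_A=\Big(\chi\,\Re\big(\tfrac52iAr^{-8}e^{-ir^3/3}\big),\ \Re(A\Psi_1)\big|_{\beta=0,\,y=0}\Big).$$
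It obeys the same bound at infinity, being a limit of normalized residuals. Also $\mathsf T'_A\in\cX$ by \eqref{Psi}. Taking $R_0$ large and then $\epsilon$ small proves ii).
\end{proof}

\begin{lemma}\label{lin}
For every real $(k,f)\in\cF$ there is a unique $(A,u)\in\mathbb C\times\cX$, with $u$ real, such that $\cL(\mathsf T_A+u)=(k,f)$. Moreover $|A|+\|u\|_\cX\leq C\|(k,f)\|_\cF$.
\end{lemma}

\begin{proof}
We write $\xi$ for $|\xi|$. In Fourier variables the system $\cL(h,\psi)=(k,f)$ is
\begin{equation}\label{Fou}
(3+\xi\partial_\xi)\hat h-\xi\hat\psi=\hat k,\qquad (\tfrac52+\xi\partial_\xi)\hat\psi+\xi^2\hat h=\hat f .
\end{equation}
Equivalently, $U=\xi^3\hat h+i\xi^{5/2}\hat\psi$ solves
\begin{equation}\label{U}
\partial_\xi\big(e^{i\Lambda}U\big)=e^{i\Lambda}\big(\xi^2\hat k+i\xi^{3/2}\hat f\big).
\end{equation}
If $k=f=0$ and $h,\psi\in L^2$, the behavior at $\xi=0$ forces $U=0$. Since $\mathsf T_A\in\cX$ only when $A=0$, this proves uniqueness. For existence we make two reductions.

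First, let $(k,f)\in W^{1,8}_{2+\gamma}\times W^{1,8}_{1+\gamma}$, and set
$$\psi=\chi\,r^{1/2}\int_r^\infty f(s)s^{-3/2}ds,\qquad h=\chi\,r\int_r^\infty(k+|D|\psi)(s)s^{-2}ds .$$
Then $\psi\in W^{2,8}_{1+\gamma}$. Using the Calder\'on--Zygmund theorem near the diagonal, the kernel $|x-x'|^{-3}$ away from it, and $\gamma<1$, we get $|D|\psi\in W^{1,8}_{2+\gamma}$. Thus $h\in W^{2,8}_{2+\gamma}\subset\cX_1$. The difference $\cL(h,\psi)-(k,f)$ is $(0,-\Delta h)$ plus a compactly supported term. It is therefore enough to treat $(k,f)\in L^8_{5+\delta}\times L^4_{4+\delta}$.

Second, replace $\hat k$ and $\hat f$ in \eqref{Fou} by their Taylor polynomials of degree two. The resulting system has a power series solution in $\xi$, which is entire. Multiply it by a smooth cutoff equal to $1$ near $0$. The inverse Fourier transform has $j$-th derivatives $O(\jb r^{-3-j})$, so it lies in $\cX$. Its image by $\cL$ is a Schwartz pair with the same moments of order at most two as $(k,f)$. We may therefore assume that these moments vanish.

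The third moments of $k$ vanish by symmetry. Let $\mathsf R=\nabla|D|^{-1}$. Expanding its kernel for $|x'|\ll|x|$ to order three for $k$ and to order two for $f$, we obtain
$$\|\mathsf Rk\|_{L^8_{5+\delta}}\leq C\|k\|_{L^8_{5+\delta}},\qquad \|\mathsf Rf\|_{L^4_{4+\delta}}\leq C\|f\|_{L^4_{4+\delta}}.$$
From now on we normalize the source to have norm one.

We solve \eqref{U} with $U(0)=0$. Since $\hat k,\hat f\in L^2\cap L^\infty$, we have $|U|\leq C\min(\xi^{5/2},\xi^2)$. So $h$ and $\psi$ are bounded in $H^{-1}$. As $\mathsf R$ commutes with $S$,
\begin{equation}\label{loc}
\begin{aligned}
\operatorname{div}\mathsf R\psi&=k-(1-S)h,&\qquad \nabla\psi&=(1-S)\mathsf Rh-\mathsf Rk,\\
\Delta h&=(\tfrac12-S)\psi-f,&\qquad \Delta\mathsf Rh&=(\tfrac12-S)\mathsf R\psi-\mathsf Rf,
\end{aligned}
\end{equation}
and $\operatorname{curl}\mathsf R\psi=0$. We use the second and the first line alternately, with local elliptic estimates. This bounds $(h,\mathsf Rh)$ in $W^{2,4}_{loc}$ and $(\psi,\mathsf R\psi)$ in $W^{1,8}_{loc}$.

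It remains to study large $r$. To a radial function $g$ associate the complex function $g+i\frac xr\cdot\mathsf Rg$. Call $H,P,K,F$ the functions associated with $h,\psi,k,f$, and let $V=H'$. Then \eqref{loc} becomes
\begin{equation}\label{ode}
\begin{aligned}
P'&=irV-iH-\tfrac ir\Im P+iK,\\
V'&=-ir^2V-\tfrac1rV+irH+\tfrac12P+i\Im P+\tfrac i{r^2}\Im H-irK-F.
\end{aligned}
\end{equation}
The vector $W=(H-iV/r^2,\ P/r+V/r^2,\ iV/r^2)\in\mathbb C^3\simeq\R^6$ satisfies
$$rW'=\big(r^3J+M+O(r^{-3})\big)W+g,\qquad |g|\leq C(|K|+|F|/r),$$
so that $g\in L^4_{5+\delta}$. Here $JW=(0,0,-iW_3)$ and
\begin{gather*}
(MW)_1=-(MW)_3=W_1-\tfrac i2W_2+\Im W_2+5W_3+\tfrac12\overline{W_3},\\
(MW)_2=-\tfrac12W_2+\tfrac{5i}2W_3 .
\end{gather*}
Since $J$ is semisimple, we can write $M=M_0+[B,J]$ with $M_0$ commuting with $J$. Explicitly,
$$M_0W=\big(W_1-\tfrac i2W_2+\Im W_2,\ -\tfrac12W_2,\ -5W_3\big).$$
On some interval $[r_0,\infty)$, the change $W=(I+r^{-3}B)\tilde W$ replaces $M$ by $M_0$ and preserves the form of the system.

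The matrix $M_0$ is diagonalizable, with double eigenvalues $1,-\frac12,-5$. So the propagator of $r^3J+M_0$ from $s$ to $r\leq s$ has norm at most $C(s/r)^5$. Integrating from infinity, a contraction argument gives for each $A$ a solution with
\begin{equation}\label{Wasym}
W=(0,0,Ar^{-5}e^{-ir^3/3})+O\big((1+|A|)r^{-5-\delta}\big).
\end{equation}
By Levinson's theorem \cite[Ch.~3, Th.~8.1]{CL}, the other four modes of the homogeneous system are asymptotic to $r$ or $r^{-1/2}$ times eigenvectors of $M_0$. If one of them were present in our solution, then $H/r$ or $P/r^{1/2}$ would have a nonzero limit. This is impossible: by the $H^{-1}$ bound, the integrals of $H$ and $P$ against a bump function adapted to $\mathcal A_R$ are $O(R)$.

Hence \eqref{Wasym} holds for some $A$, and the local bounds at $r_0$ give $|A|\leq C$. Finally,
$$H=W_1+W_3,\qquad V=-ir^2W_3,\qquad P=r(W_2+iW_3),$$
while $P'$ and $V'$ are given by \eqref{ode}. Taking real parts, we get $\|(h,\psi)-\mathsf T_A\|_\cX\leq C$.
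\end{proof}

For the last lemma we use the norms
$$|\eta|_a=\|\eta\|_{L^\infty_{2+\gamma}}+\|\nabla\eta\|_{L^\infty_{3+a}},\qquad [\mu,\sigma]_b=\|\mu\|_{L^\infty_{1+b}}+\|\nabla\mu\|_{L^8_{2+b}}+\|\sigma\|_{L^\infty_{2+b}}.$$

\begin{lemma}\label{layer}
Let $\beta$ be small.

i) Let $(a,b)=(\delta,0)$ or $(0,\delta)$. For small $|\eta|_0$ and $|h|_a$, the difference
$$T[\eta+h;\mu,\sigma]-T[\eta;\mu,\sigma]$$
extends analytically to complex $(\eta,h,\mu,\sigma)$. Its norm in $\cF_2\times\cF_1^3$ is at most $C|h|_a[\mu,\sigma]_b$.

ii) Let $\mu\in\cX_2$ and $(w,v)=T[0;\mu,0]$. Then $\|v\|_{L^8_{2+\delta}}\leq C\|\mu\|_{\cX_2}$ and
$$\|w-\mu\|_{\cF_2}+\|\Gamma\cdot v-S\mu\|_{\cF_2}+\|\nu\cdot v-|D|\mu\|_{\cF_1}\leq C|\beta|\,\|\mu\|_{\cX_2}.$$
\end{lemma}

\begin{proof}
We first recall some classical facts. Let $Z=(x,0)+B(x)$ with $\|\nabla B\|_\infty$ small. The nontangential limit from below of $\frac1{2\pi}\int\frac{z-Z(x')}{|z-Z(x')|^3}g(x')dx'$ is
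$$\mathsf C_Zg(x)=-\frac{N}{N\cdot N}\,g(x)+\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{Z(x)-Z(x')}{|Z(x)-Z(x')|^3}\,g(x')dx',$$
and the nontangential maximal operator is bounded on $L^8$ \cite{FJR,V}. The $n$-th Calder\'on commutator has norm at most $C^{n+1}\|\nabla B\|^n_\infty$ on $L^8$ \cite{Ca,CMM}. Expand the kernel in powers of $(B(x)-B(x'))/|x-x'|$ and use the method of rotations. This shows that $\mathsf C_Z$ is a bounded analytic function of $\nabla B$, in a small complex ball of $L^\infty$, with values in the operators on $L^8$.

For compactly supported densities, an integration by parts gives
$$\nabla\mathcal G(z)=\frac1{2\pi}\int\frac{z-Z}{|z-Z|^3}\wedge(\partial_1\mu\,\partial_2Z-\partial_2\mu\,\partial_1Z)\,dx'-\frac1{2\pi}\int\frac{z-Z}{|z-Z|^3}\,\sigma\,dx'.$$
So $v$, and the double layer part of $w$, are expressed through $\mathsf C_Z$.

We estimate on $\mathcal A_R$. Let $\theta$ be a radial cutoff at scale $R$, equal to $1$ for $R/4\leq r\leq4R$ and supported in $R/8\leq r\leq8R$. For $R\leq8$ we drop the lower bounds on $r$. The near part of the densities is $\theta(\mu,\sigma)$, and the far part is the rest.

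i) In the near part we can cut off $h$ at scale $R$. Then $\|\nabla(h\nu)\|_\infty\leq CR^{-3-a}|h|_a$. By the analyticity of $\mathsf C_Z$, the differences of $v$ and of the double layer part of $w$ have $L^8$ means bounded by
$$CR^{-5-\delta}|h|_a[\mu,\sigma]_b\qquad\text{and}\qquad CR^{-4-\delta}|h|_a[\mu,\sigma]_b .$$
The single layer part of $w$ also satisfies the second bound, because its kernel changes by at most $CR^{-3-a}|h|_a/|x-x'|$.

Let $\phi^0$ and $\phi^1$ be the far potentials for the surfaces $Z^0=\Gamma+\eta\nu$ and $Z^1=Z^0+h\nu$. They are analytic in $z$ within a distance $cR$ of $\Gamma(\mathcal A_R)$, where $|Z^j(x')-z|\gtrsim R+|x'|$. Differentiating the kernels,
\begin{align*}
|\nabla^k\phi^0|&\leq C_kR^{-1-k}\log(2R)\,[\mu,\sigma]_b,\\
|\nabla^k(\phi^1-\phi^0)|&\leq C_k|h|_a[\mu,\sigma]_b\int\frac{\jb{x'}^{-4}dx'}{(R+|x'|)^{2+k}}\leq C_kR^{-2-k}|h|_a[\mu,\sigma]_b .
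\end{align*}
Since $\gamma>\delta$, for $k=0,1$ we get
$$\nabla^k\phi^1(Z^1)-\nabla^k\phi^0(Z^0)=\nabla^k(\phi^1-\phi^0)(\Gamma)+O\big(R^{-4-\delta-k}|h|_a[\mu,\sigma]_b\big).$$
The first term on the right is bounded in $W^{1,8}_{2+k}$. All the pieces are analytic, with bounds uniform in $R$, and i) follows.

ii) For $\beta=0$, \eqref{G} is the Poisson integral, so $w=\mu$ and $v=(\nabla\mu,|D|\mu)$. We have $\mu\in L^\infty_{1+\gamma}$ with $\gamma<1$. Hence the far parts of $w$ and $v$, and their derivatives in $\beta$, are bounded in $W^{1,\infty}_{1+\gamma}$ and $W^{1,\infty}_{2+\gamma}$ respectively. For $R\leq8$ the near part is handled by the analyticity of $\mathsf C_Z$. The $L^8$ bound on $\mathsf C_Z$ gives the estimate for $v$ for every $R$.

For $R\geq16$ the near part lives on the exact cone, and we rescale to $R=1$. On a smooth surface, $\mu\mapsto w-\mu$ and $\mu\mapsto\nu\cdot v$ are classical pseudodifferential operators of orders $-1$ and $1$. The principal symbol of the second one is the length of the covector \cite[Ch.~7, \S11]{T}. Their symbols depend smoothly on $\beta$.

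The first operator vanishes for $\beta=0$, so it maps $W^{k,8}$ to $W^{k+1,8}$ with norm $O(\beta)$. This also controls $\Gamma\cdot v-S\mu=S(w-\mu)$.

In polar coordinates $(r,\vartheta)$, the principal symbol of $\mu\mapsto\nu\cdot v-|D|\mu$ is
$$\big(\xi_r^2+\xi_\vartheta^2/(r\cos\beta)^2\big)^{1/2}-\big(\xi_r^2+\xi_\vartheta^2/r^2\big)^{1/2},$$
which is divisible by $\xi_\vartheta$. So this operator is $B_1\partial_\vartheta+B_2$, where $B_1$ and $B_2$ have order zero and size $O(\beta)$. On radial functions it is thus bounded on $W^{k,8}$ with norm $O(\beta)$.

We use these bounds with $k=2$ for the component of $\mu$ in $W^{2,8}_{1+\gamma}$, and with $k=0$ for the other component. Undoing the scaling gives ii).
\end{proof}

\section{Appendix: computations on the ripples}

We first compute, for large $r$, the residual of $h=h_A$ with the potential $m/|z|+\phi$, where $\phi=\Re(A\phi_1+A^2\phi_2)$. Here $h=O(r^{-5})$ and $\phi=O(r^{-4})$, and each derivative costs $r^2$. The relation $\frac32m=\tan\beta$ cancels the terms of order $1/r$ in $\mathcal B$. Let $\mathsf U=r+m/r^2$. Expanding at $y=0$ and using \eqref{Kk},
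\begin{align*}
\mathcal K&=\big[h-\mathsf Uh'-\phi_y\big]+\big[h'\phi_r-h\phi_{yy}\big]+O(\epsilon r^{-8}),\\
\mathcal B&=\tfrac{m^2}{2r^4}+\big[\tfrac12\phi-\mathsf U\phi_r-h''-\tfrac1rh'\big]+\big[\tfrac12|\nabla\phi|^2-rh\phi_{ry}\big]+O(\epsilon r^{-7}).
\end{align*}

Put $q=-5-i\lambda$ and $\alpha=Ar^qe^{-ir^3/3}$. By \eqref{hA} and \eqref{phin}, the first harmonics of $h$ and of $\phi|_{y=0}$ are the real parts of $(1+c_*r^{-3})\alpha$ and $ir\alpha$. Up to errors of relative size $r^{-6}$, their derivatives are the real parts of
\begin{align*}
h'&:\ \big(-ir^2+(q-ic_*)/r\big)\alpha,& h''&:\ \big(-r^4-(2iq+2i+c_*)r\big)\alpha,\\
\phi_r&:\ \big(r^3+i(q+1)\big)\alpha,& \phi_y&:\ \big(ir^3-q-\tfrac32+\tfrac i2\tan\beta\big)\alpha .
\end{align*}
Up to the errors above, their contributions to the linear brackets are the real parts of
$$\big(\tfrac52+i(c_*+m-\tfrac12\tan\beta)\big)\alpha\qquad\text{and}\qquad \big(iq+\tfrac52i-m+c_*\big)r\alpha .$$
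Both vanish by \eqref{par}.

To leading order, the quadratic brackets are
$$2r^5\,\Re\alpha\,\Im\alpha=r^5\,\Im(\alpha^2)\qquad\text{and}\qquad \tfrac12r^6|\alpha|^2-r^6(\Re\alpha)^2=-\tfrac12r^6\,\Re(\alpha^2).$$
The second harmonics of $h$ and of $\phi|_{y=0}$ are the real parts of $-\frac14r^2\alpha^2$ and $-\frac34ir^3\alpha^2$. They contribute $\Re(ir^5\alpha^2)$ and $\frac12r^6\Re(\alpha^2)$ to the linear brackets, which cancels the quadratic ones. Therefore
\begin{equation}\label{resid}
\mathcal K=O(\epsilon r^{-8}),\qquad \mathcal B=\frac{m^2}{2r^4}+O(\epsilon r^{-7}).
\end{equation}

Next we compute the Fourier transform of $g=\chi\,\Re(Ar^{-5}E(r))$, namely
$$\hat g(\xi)=2\pi\int_0^\infty g(r)J_0(r|\xi|)\,r\,dr .$$
We use the expansion of $J_0(s)$ at infinity, whose first term is $(2/\pi s)^{1/2}\cos(s-\frac\pi4)$. The only stationary phase is $r|\xi|-r^3/3$, at $r=|\xi|^{1/2}$. There it equals $\Lambda(\xi)$ and its second derivative is $-2|\xi|^{1/2}$. Hence, as $|\xi|\to\infty$,
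\begin{equation}\label{stat}
\hat g(\xi)=\sqrt2\,\pi\,|\xi|^{-3}\,\Im\big(Ae^{i\Lambda(\xi)-\frac i2\lambda\log|\xi|}\big)+O(|\xi|^{-9/2}).
\end{equation}

\begin{remark}
For the solution of Theorem \ref{th} we have $\eta-g\in H^2$. So \eqref{stat} also describes the high frequencies of the nonlinear profile, modulo $H^2$. The angle of the cone changes their phase but not their rate of decay, because $\Re q=-5$ for all $\beta$. This is what keeps the quadratic terms borderline in \eqref{Q}. The proof does not cover cones of large slope, non-circular cones, or the initial flows homogeneous of degree $-\frac12$ that are also considered in \cite{SL}. We do not address uniqueness among general solutions with datum \eqref{cone}.
\end{remark}

\end{document}
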